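\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\HH{\mathbb H}
\def\g{\mathfrak g}\def\s{\mathfrak s}\def\vv{\mathfrak v}
\def\E{\mathcal E}\def\OO{\mathcal O}\def\bdy{\partial}\def\eps{\varepsilon}
\def\SL{\operatorname{SL}}\def\Hom{\operatorname{Hom}}

\begin{document}
\title{Virtual Convex Gluing of Generalized Cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a compact orientable $3$-manifold with non-empty boundary, obtained by gluing finite-volume hyperbolic manifolds along tori by arbitrary maps. We show that a finite cover of $Y$ has a properly convex projective structure whose ends are diagonalizable generalized cusps, and that the double of this cover is a closed properly convex manifold. For manifolds with boundary this is the converse, up to finite covers, of Benoist's structure theorem. The main step is that, on finite covers of any cusped hyperbolic $3$-manifold, the shapes of all the cusps but one can be prescribed arbitrarily.
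\end{abstract}
\maketitle

A \emph{piece} is a compact, connected, orientable $3$-manifold with non-empty boundary whose interior is hyperbolic of finite volume. Benoist \cite{Be} proved that a closed, indecomposable, properly convex $3$-manifold splits along totally geodesic tori and Klein bottles into manifolds that admit hyperbolic structures. Ballas, Danciger and Lee \cite{BDL} asked for the converse: is a union of pieces properly convex?

A torus in Benoist's splitting has a diagonalizable generalized cusp on each side, and the two cusps determine the same point of the moduli space of Ballas, Cooper and Leitner \cite{BCL1,BCL2}. That space fibers over the space of \emph{shapes}, or conformal structures, of the torus. So there are two difficulties. A piece has to be deformed to open its cusps, and there may be cohomological obstructions to doing so. More seriously, the two hyperbolic shapes on a torus are usually far apart, and no small deformation makes them agree.

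Finite covers remove both difficulties, provided each piece has one cusp to spare. In a suitable cover the spare cusp has many lifts, and once these have been opened they absorb every obstruction. In a further long cyclic cover one then makes a deformation that is tiny at every place, but accumulates along the remaining cusps and changes their shapes by any desired amount. Each piece passes the cost to a neighbor through its spare cusp, and the last piece passes it to the boundary.

\section{Summary of results}

\begin{theorem}\label{main}
Suppose $Y$ is a connected orientable $3$-manifold obtained from finitely many pieces by identifying some pairs of boundary tori, using arbitrary diffeomorphisms, and suppose $\bdy Y\ne\emptyset$. Then some finite cover $\widetilde Y$ has a properly convex structure with totally geodesic boundary. The ends of its interior are diagonalizable generalized cusps, and the double of $\widetilde Y$ is a closed properly convex manifold.
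\end{theorem}

In particular, finite-index subgroups of $\pi_1Y$, and of the fundamental group of its double, embed discretely in $\SL(4,\R)$. With Benoist's theorem one obtains a topological characterization.

\begin{corollary}\label{char}
Let $Y$ be a compact, orientable, irreducible $3$-manifold that is not Seifert fibered, and whose boundary is a non-empty union of incompressible tori. Then some finite cover of $Y$ has a properly convex double if and only if some finite cover of $Y$ is a union of pieces.
\end{corollary}

A torus cusp is recorded by its \emph{extended holonomy} $H_1(T;\R)\to\SL(4,\R)$, up to conjugacy. This does not change under finite covers of $T$. Section \ref{cusps} gives coordinates $(\tau,\beta,\nu)$ for extended holonomies, where $\tau$ is the shape and $\beta,\nu\in\C$. The \emph{standard} (hyperbolic) cusps are those with $\beta=\nu=0$. We call a holonomy \emph{round} if $|\nu|<|\beta|^2/100$. Round holonomies belong to diagonalizable generalized cusps.

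\begin{theorem}\label{shapes}
Let $Y_0$ be a piece with boundary tori $T_0,\dots,T_k$. Let $\tau_0$ be the hyperbolic shape of $T_0$, let $U_0$ be a neighborhood of $(\tau_0,0,0)$, and let $\tau_1,\dots,\tau_k$ be arbitrary shapes on $T_1,\dots,T_k$. There are a finite cover $N$ of $Y_0$ and neighborhoods $U_j$ of $(\tau_j,0,0)$, for $j\ge1$, with the following property.

Given round $\theta_j\in U_j$ for $j\ge1$, there is a properly convex structure on $N$ with totally geodesic boundary, in which every torus over $T_j$ has extended holonomy $\theta_j$, and every torus over $T_0$ has round holonomy in $U_0$.
\end{theorem}

The earlier results on opening the cusps of a general piece, in \cite{BDL} and \cite{Ba}, are local, and assume that the piece is infinitesimally rigid relative to its boundary in the sense of Heusener and Porti \cite{HP}. Under that assumption \cite{BDL} shows that the double of one piece is properly convex. It also gives special gluings of covers of reflection orbifolds. Theorem (\ref{main}) assumes nothing about the pieces or the gluing maps. The boundary is essential to our method, as it is in Leeb's theorem on non-positive curvature for graph manifolds \cite{Le}. We do not settle the virtual question for all closed unions of pieces, although (\ref{main}) applies to each of them after cutting along any one torus.

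We use three known results. Here $\Gamma$ is the fundamental group of a piece and the $P_j$ are its cusp subgroups.
\begin{itemize}
\item[(V1)] The piece virtually fibers, finitely generated subgroups of $\Gamma$ are separable, and geometrically finite subgroups are virtual retracts \cite{Ag,Wi,CDW}.
\item[(V2)] For each $j$ let $N_j$ be either $nP_j$, or the subgroup generated by $n$ times a fixed slope. If $n$ is large and sufficiently divisible, then $\Gamma/\langle\langle N_j\rangle\rangle$ is hyperbolic and virtually compact special, and each $P_j/N_j$ embeds in it \cite{Os,Wi}. So it is residually finite and virtually torsion-free, and its quasiconvex subgroups are virtual retracts \cite{HW}. Suppose every $N_j=nP_j$, and $H=P_1*F$ is a given geometrically finite subgroup, with $F$ free and all parabolics conjugate in $H$ into $P_1$. Then for large $n$ the image of $H$ is quasiconvex and equals $(P_1/nP_1)*F$ \cite{AGM}.
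\item[(V3)] Regard the universal cover $X$ of the piece as $\HH^3$ minus horoballs. A quasigeodesic in $X$ passes within bounded distance of each point of $X$ that lies near the hyperbolic geodesic joining its endpoints \cite[\S\S7--8]{Hr}.
\end{itemize}

Section \ref{cusps} describes the cusps and a criterion for convexity. Section \ref{flex} introduces flexible representations, and constructs them from a cohomological statement that is proved in Sections \ref{links} and \ref{jumps}. Section \ref{stretch} changes the shapes. The theorems are proved in Section \ref{proofs}, and some routine arguments are in an appendix.

Several ideas are borrowed. The locus $\nu=0$ is essentially the slice of \cite{BDL}, and the patching of concave functions follows Cooper, Long and Tillmann \cite{CLT}. Using finite covers to isolate orbits of a flow in a face of Fried's cone \cite{Fr} is in the spirit of Liu \cite{Liu}. The stretching imitates the effect of bending on a cusp \cite{BM}, without any totally geodesic surface, and uses exponentially accurate averaging as in \cite{Ne}.

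\section{Cusps and gauges}\label{cusps}

Set $G=\SL(4,\R)$. Under $\operatorname{SO}(3,1)$ its Lie algebra splits as $\g=\s\oplus\vv$, the skew and the traceless symmetric operators on $\R^{3,1}$. We use the trace form on $\g$.

Let $m,c$ be a basis of $H_1(T;\R)$ and put $\zeta=x+iy$. Let $\mathcal A$ be the quotient of $\R[x,y]$ by the real and imaginary parts of
\begin{equation}\label{alg}\zeta^2-\beta\bar\zeta-\nu.\end{equation}
It has basis $1,x,y,|\zeta|^2$. Given $\tau=(\tau',\tau'')$ with $\tau'>0$, let $m$ and $c$ act on $\mathcal A$ as multiplication by $\exp(\tau'x+\tau''y)$ and $\exp y$, rescaled to have determinant one. This is the extended holonomy with coordinates $(\tau,\beta,\nu)$. Its shape is the conformal structure in which $x,y$ are orthonormal. Neither the shape nor roundness depends on the basis.

\begin{lemma}\label{coords}
Near a standard representation $\Hom(\pi_1T,G)$ is smooth, and $(\tau,\beta,\nu)$ is a conjugation-invariant submersion whose derivative identifies $H^1(T;\g)$ with $\R^2\times\C^2$. The subspace $H^1(T;\vv)$ is the $\beta$-plane, and $H^1(T;\s)$ is the $(\tau,\nu)$-space.
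\end{lemma}

The proof is in the appendix. In these terms, infinitesimal rigidity of a complete hyperbolic piece $N$ with $k$ cusps says \cite[Ch.\ 8]{Ka} that
\begin{equation}\label{garland}d\nu:H^1(N;\s)\longrightarrow\C^k\quad\text{is an isomorphism.}\end{equation}

A \emph{gauge} on a manifold modelled on the projective sphere is a smooth positive function on the tautological bundle of rays that is homogeneous of degree one, and whose Hessian is negative definite transverse to the rays. There are two \emph{model ends}.

A standard holonomy fixes the vector $e_\infty=|\zeta|^2$ and the covector $\xi$ given by evaluation at $0$. It preserves a quadratic form $Q$ of signature $(1,3)$, and hence every $Q+\lambda\xi^2$. The model is the quotient of a horoball, with the square root of any such form as gauge.

For a round holonomy, (\ref{alg}) has four roots $\zeta_0,\dots,\zeta_3\in\C$. They are close to the center and the vertices of an equilateral triangle. The evaluations $\xi_i$ at these roots are eigencovectors. Let $e_\infty=|\zeta|^2+\cdots$ be the equation of the circle through $\zeta_1,\zeta_2,\zeta_3$. Write the centroid of the four roots as $\sum_1^3a_i\zeta_i$, and $\zeta_0=\sum_1^3b_i\zeta_i$, with positive barycentric coordinates. Let $\mathsf p$ and $\mathsf q$ be any positive multiples of $\prod_1^3\xi_i^{a_i}$ and $\prod_1^3\xi_i^{b_i}$. Then
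$$\mathsf p\cdot\left(1-(\xi_0/\mathsf q)^2\right)$$
is invariant. It is a gauge along the triangle $\{\xi_0=0,\ \xi_1,\xi_2,\xi_3>0\}$, and so by cocompactness on $|\xi_0|\le\delta\mathsf q$ for some $\delta>0$. The model is the quotient of $0\le\xi_0\le\delta\mathsf q$. This is a collar of a totally geodesic torus, and deleting the torus leaves a diagonalizable generalized cusp. As a round holonomy tends to a standard one, every $\xi_i$ tends to $\xi$, and $e_\infty$ tends to $|\zeta|^2$.

\begin{definition}
Suppose $N$ is a piece, and $\rho:\pi_1N\to G$ is standard or round on each boundary torus. Then $\rho$ is {\em convex} if $N$ minus its standard tori has a projective structure with holonomy $\rho$, and a gauge, that agree with a model near each torus.
\end{definition}

The hyperbolic holonomy is convex. To compare representations on covers, fix a cell structure on $N$. A \emph{connection} labels the oriented edges by elements of $G$. It is \emph{flat} if the product around every face is $1$. Closeness of connections is measured in the supremum over the edges.

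\begin{lemma}\label{stable}
Let $\rho$ be a convex flat connection on $N$, and $C\ge1$. There is $\eps>0$ with the following property. Suppose $\rho'$ is a flat connection on any finite cover, $\eps$-close to the lift of $\rho$. Suppose each boundary torus $T'$, lying over $T$, satisfies one of the following.
\begin{itemize}
\item[(a)] $T'\to T$ has degree one, and $T'$ is standard or round.
\item[(b)] $T$ and $T'$ are standard, the labels on $T'$ preserve the rays of $e_\infty$ and $\xi$, and there is a parallel covector on $T'$ that lies in $[C^{-1},C]\cdot\xi$ at each vertex.
\end{itemize}
Then $\rho'$ is convex.
\end{lemma}
\begin{proof}
Let $\varphi$ be the gauge. In a standard end $\varphi/\xi\to\infty$. Truncate each such end, keeping a collar across which $\varphi/\xi$ grows from some $r$ to $100C^2r$. The Ehresmann--Thurston construction uses a partition of unity, so it is uniform in the cover. It gives a nearby projective structure with holonomy $\rho'$ on the truncated cover, and a nearby gauge $\varphi'$. The round models vary smoothly, so we may keep them near the tori over round tori.

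Suppose $T$ is standard. The boundary torus of the truncation is transverse to the lines through the new $e_\infty$. It is therefore a graph over the plane, or triangle, obtained by projecting from $e_\infty$. Attach the region above this graph, stopping at $\xi_0=0$ in the round case.

There is a model gauge $\varphi_T$, defined on this region and on the collar, with $\varphi_T/\xi\in[(2C)^{-1},2C]$ on the collar. In the standard case use $(\xi'^2+\delta Q')^{1/2}$, where $\xi',Q'$ are the new invariants and $\delta$ is small. In the round case take $\mathsf q$ large.

Let $\mu$ be smooth and concave, with $\mu(t)=t$ for $t\le1/2$ and $\mu(t)=1$ for $t\ge2$. Then $\varphi'\mu(10Cr\varphi_T/\varphi')$ is a gauge on the collar. It equals $\varphi'$ on one side and $10Cr\varphi_T$ on the other.
\end{proof}

\begin{lemma}\label{glue}
Suppose $Y$ is a union of pieces, each with a convex representation that is round on all its tori. Suppose identified tori have conjugate holonomy. Then $Y$ is properly convex with totally geodesic boundary, and its double is properly convex.
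\end{lemma}
\begin{proof}
Rescaling the $\xi_i$ changes $\mathsf p$ and $\xi_0/\mathsf q$ by arbitrary constants. So two matching collars can be joined, using an element of $\operatorname{GL}(4,\R)$, to form $|\xi_0|\le\delta\mathsf q$ with its model gauge. Doing the same along $\bdy Y$ gives a gauge $\varphi$ on the double.

The bundle of rays, modulo multiplication by $2$, is a closed affine manifold. On it the closed form $-d\log\varphi$ has positive definite covariant derivative. By Koszul's theorem \cite{Ko} its universal cover is a convex cone containing no line. So the double is properly convex, and $Y$ is cut from it by totally geodesic tori.
\end{proof}

\section{Flexible representations}\label{flex}

Divide the boundary of a piece $N$ into \emph{free} tori $\bdy_f$ and \emph{controlled} tori $\bdy_c$. Covers inherit this division. Given $\rho$, standard or round on each torus, set
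$$K=\ker\left(H^1(N;\g)\to H^1(\bdy_f;\g)\right).$$

\begin{definition}
The representation $\rho$ is {\em flexible} if
\begin{itemize}
\item[(F1)] $K=0$, and
\item[(F2)] no non-zero element of $\g$ is fixed by all conjugates of the free cusp subgroups.
\end{itemize}
\end{definition}

Condition (F2) holds for the hyperbolic holonomy. It is witnessed by finitely many group elements. So it persists under small deformations, including those on a cover to which the free tori lift with degree one.

Let $\mathcal X$ be the manifold of connections near $\rho$ that are flat on $\bdy N$. The logarithms of the products around the faces form a cochain $F(x)\in C^2(N,\bdy N;\g)$. Let $\delta$ be the coboundary for $\rho$, and $\delta^*$ its adjoint. For $\lambda\in C^3(N;\g)$ set
$$\Phi(x,\lambda)=F(x)+\delta^*\lambda.$$

\begin{lemma}\label{Phi}
Assume (F2).

(a) Every zero of $\Phi$ near $(\rho,0)$ has $\lambda=0$, and so is a flat connection. This holds uniformly on all cyclic covers to which the free tori lift.

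(b) If the labels on $\bdy_c$ are held fixed, the cokernel of $d\Phi$ is $K^*$.
\end{lemma}
\begin{proof}
By (F2) and duality, $H^3(N,\bdy N;\g\otimes u)=0$ for every unitary character $u$ that is trivial on $\bdy_f$. By compactness, $\delta\delta^*$ is uniformly invertible in $\ell^2$ on the covers in (a).

The faces of a $3$-cell satisfy the Bianchi identity, so $\|\delta F(x)\|_2\le C\eps\|F(x)\|_2$ when $x$ is $\eps$-close to $\rho$. With $F=-\delta^*\lambda$ this forces $\lambda=0$.

The cokernel in (b) is $H^2(N,\bdy N;\g)$ modulo the image of $H^1(\bdy_f;\g)$, and this is dual to $K$.
\end{proof}

Hence at a flexible representation every small deformation of the holonomy of the controlled tori extends over $N$.

In the next statement the cohomology is that of the hyperbolic holonomy. Classes in $K$ are represented by forms vanishing near $\bdy_f$, chosen linearly.

\begin{proposition}\label{linear}
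Let $T_0$ be a boundary torus of a piece. There are a finite cover $M_0$, and a torus $T$ of $M_0$ over $T_0$, with the following property. Declare $T$ to be the only free torus of $M_0$. Every finite cover of $M_0$ has a finite cover $N$, with an abelian group $A$ of covering transformations and a class $a\in H^1(N,\bdy_c;\vv)$, such that:
\begin{itemize}
\item[(a)] $A$ acts trivially on $K$.
\item[(b)] $a$ is non-zero on every free torus. It is a sum of eigenvectors for characters of $A$, no three of which, allowing repetition, have trivial product.
\item[(c)] The map $H^1(N,\bdy_c;\g)\to K^*$ given by $x\mapsto\int_N\langle\,\cdot\,,[a,x]\rangle$ is onto.
\end{itemize}
\end{proposition}

This is proved in Section \ref{jumps}.

\begin{proposition}\label{base}
On such an $N$ there are convex flexible representations, arbitrarily close to the hyperbolic one, that are round on the free tori and standard on the controlled tori.
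\end{proposition}
\begin{proof}
Write $K=K_\s\oplus K_\vv$. Restrict $\Phi$ to the connections that are standard on $\bdy_c$, with varying shapes. The cokernel of $d\Phi$ is now dual to the space of $b\in K$ that are orthogonal to the $\tau$-plane of each controlled torus. That plane is a complex line in $H^1(T;\s)$, and is its own orthogonal there. So by (\ref{garland}) the cokernel is $K_\vv^*$.

Use an $A$-invariant cell structure. Let $\mathcal Z$ be the preimage under $\Phi$ of an invariant complement to the image of $d\Phi$. It is a manifold, and $\Phi$ restricts to an $A$-invariant map $o:\mathcal Z\to K_\vv^*$ with zero derivative. The Hessian of $o$ is the cup product \cite{GM}.

By (\ref{garland}), the equations $\nu=0$ on the free tori define an invariant submanifold of $\mathcal Z$, and $a$ is tangent to it. In an equivariant chart of this submanifold consider the line $sa$. The quadratic term of $o(sa)$ vanishes because $[\vv,\vv]\subset\s$. The cubic term vanishes by (\ref{linear})(a) and (b). So $o(sa)=O(s^4)$.

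By (\ref{linear})(c), the derivative of $o$ at $sa$ has a right inverse of norm $O(1/s)$. Newton's method gives a zero $\rho_s\in\mathcal Z$ within $O(s^3)$ of $sa$. On each free torus it has $\nu=O(s^3)$ and $|\beta|\asymp s$, so it is round there. It is convex by (\ref{stable}).

Finally, with the labels on $\bdy_c$ fixed, $d\Phi$ at $\rho_s$ has the form $D_0+sD_1+O(s^2)$. The induced map $D_1:\ker D_0\to\operatorname{coker}D_0=K^*$ is the surjection in (\ref{linear})(c). Hence $d\Phi$ is onto for small $s>0$, and $\rho_s$ is flexible by (\ref{Phi}).
\end{proof}

\section{Links and levels}\label{links}

The purpose of this section is to find cohomology classes that increase along a pseudo-Anosov flow everywhere except at one cusp, and for which the cheapest returns to that cusp are prescribed.

\subsection{The cover $M_0$}
Pass to a fibered cover, with fibered class $\kappa_0$. Choose a cusp subgroup $P_*$ over $T_0$ and a geometrically finite subgroup $P_* *\Z$. By (V1) a further cover retracts onto this subgroup. Pull back the class that equals $\kappa_0$ on $P_*$ and is zero on $\Z$. The result has infinitely generated kernel, so it is not fibered.

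A norm-minimizing dual surface has a component whose class $\alpha_0$ is non-zero on $P_*$. This component is non-separating and is not a fiber, so it is geometrically finite \cite{Bo}. Choose a lift $W\subset\HH^3$ that meets the horosphere $B_0$ of $P_*$, and extend it vertically into the horoballs. Its stabilizer $S$ is free, and $S\cap P_*=\ker(\kappa_0|P_*)$.

With $B_0$ centered at $\infty$, the limit set of $W$ lies in a strip. Let $M_0$ be a cyclic cover dual to $\alpha_0$ of large prime degree. Set $\Gamma=\pi_1M_0$, let $P$ be the stabilizer of $B_0$, and let $T=B_0/P$. Then $S\subset\Gamma$, and the $P$-translates of the closed strip are disjoint. The translates of $W$ are \emph{walls}, and $PW$ is the \emph{cluster} of $B_0$. There is an integer $w$ such that $\kappa_0|P$ is $w$ times the signed number of crossings with this cluster.

\subsection{Links}
For pseudo-Anosov maps see \cite{FLP}. Let $\OO$ be the universal cover of the interior of the fiber. The interior of $X=\widetilde M_0$ is $\OO\times\R$, with \emph{time} coordinate $t$, and the suspension flow increases $t$. Flow lines are uniform quasigeodesics in $X$. From now on a \emph{horosphere} is a component of $\bdy X$ over $T$.

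A \emph{prong at $B$} is a stable or unstable ray in $\OO$ that issues from the puncture of the horosphere $B$. In a finite-index subgroup of $\Gamma$, the stabilizer of $B$ has a basis $m,c$, where $c$ generates the stabilizer of each prong at $B$. The forward orbit of $x\in\OO$ approaches $B$ if $x$ is on a stable prong at $B$. Otherwise it eventually leaves every bounded neighborhood of $B$, because the transverse measure between $x$ and the puncture is expanded.

A \emph{link from $B$ to $B'$} is a pair $(u,\ell)$ of an unstable prong at $B$ and a stable prong at $B'$ that cross. A singular stable leaf meets a singular unstable leaf at most once in the completion of $\OO$. So $B\ne B'$, and there is at most one link from $B$ to $B'$.

Let $R\subset\OO$ be a lift of a Markov rectangle. Let $\Sigma$ be the semigroup of $h\in\Gamma$ such that $\kappa_0(h)>0$ and the interiors of $R$ and $hR$ meet. If $u$ and $\ell$ cross $R$ and $h\in\Sigma$, then $h\ell$ crosses $R$, so $(u,h\ell)$ is a link. Every prong has a translate that crosses $R$. The following is proved in the appendix.

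\begin{lemma}\label{semi}
The semigroup $\Sigma$ generates $\Gamma$, and so is Zariski dense in the real group $\operatorname{PSL}(2,\C)$. It contains infinitely many loxodromics $h$ with $\alpha_0(h)\ne0$, no two of which have conjugate non-trivial powers.
\end{lemma}

Let $u$ and $\ell$ be prongs at different horospheres $B$ and $B'$, with stabilizers generated by $c$ and $c'$. Write $\log c=p\wedge e$ and $\log c'=p'\wedge e'$, where $p,p'$ are null, and $e,e'$ are unit vectors in the Euclidean plane $\langle p,p'\rangle^\perp$. Let $n\perp e$ and $n'\perp e'$ be unit vectors in the same plane. The centralizer $\g^c$ has basis
\begin{equation}\label{cent}
p\wedge e,\quad p\wedge n,\quad n\otimes n-\tfrac14\operatorname{Id},\quad p\odot n,\quad p\otimes p,
\end{equation}
and the last two span $I_B=(m-1)\g^c$. The space of coinvariants $\g_c$ is dual to $\g^c$.

The pair $(u,\ell)$ is \emph{generic} if the angle $\vartheta$ between $e$ and $e'$ is not a multiple of $\pi/6$. In $\mathfrak{sl}(2,\C)$ this says that $(\operatorname{tr}(\log c\log c'))^6$ is not real, a Zariski open condition. Pairing (\ref{cent}) with the corresponding basis of $\g^{c'}$ gives a block diagonal matrix, which is singular only when $\cos\vartheta\in\{0,\pm\frac12\}$. So $\g^{c'}\to\g_c$ is an isomorphism for a generic pair.

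An element $F=F_\s+F_\vv$ of $\g$, viewed as a bilinear form, is \emph{invisible} to $(u,\ell)$ if
$$F_\vv(p,n')=0\qquad\text{and}\qquad F_\s(e,n)=0.$$
Finitely many orbits of links suffice to see every cohomology class on every cover.

\begin{lemma}\label{test}
There are finite sets $\mathcal U$ and $\mathcal L$ of unstable and stable prongs crossing $R$, with all pairs generic, such that the following holds for each $h\in\Sigma$. Let $b$ be a $\g$-valued cocycle on a subgroup of $\Gamma$, and $B\mapsto F_B\in\g$ a function with $F_{\gamma B}=\gamma F_B+b(\gamma)$. If $F_{B'}-F_B$ is invisible to every $\Gamma$-translate of every link in $\mathcal U\times h\mathcal L$, then $b$ is a coboundary.
\end{lemma}

The proof is linear algebra, and is in the appendix.

A \emph{pairing} is a $\Gamma$-invariant set of generic links such that each orbit of prongs occurs in exactly one of its orbits of links. For a large number $L$ we choose pairings $\E_0,\dots,\E_r$. Their orbits are represented by links $(u_a,h_a^{n_a}\ell_a)$, where $(u_a,\ell_a)$ is a generic pair crossing $R$, and $h_a$ is as in (\ref{semi}). Only the exponents $n_a$ depend on $L$.

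The \emph{test links} come from the pairs in $\mathcal U\times\mathcal L$, all with the same $h_a$ and $n_a$. There is one pairing $\E_i$, with $i\ge1$, for each orbit of test links, and it contains that orbit. All the remaining $h_a$ are different from each other and from the one used for the test links. We require
$$n_a\kappa_0(h_a)=\lambda_aL+O(1),\qquad
\lambda_a=\begin{cases}1.3&\text{in }\E_0,\\ 1.2&\text{for test links},\\ 1.1&\text{otherwise.}\end{cases}$$
This is compatible with genericity. Indeed genericity of $(u_a,h_a^j\ell_a)$ is the non-vanishing of a reversible linear recurrence in $j$ that is non-zero at $j=0$, so its runs of zeros are bounded. The same applies to a product of such recurrences. For large $L$ the pairings are disjoint.

\subsection{Levels}

\begin{lemma}\label{levels}
If $L$ is large and $i\ge1$, then the links of $\E_0\cup\E_i$ are the edges of a forest on the set of horospheres. The stabilizer $H_i$ of the tree containing $B_0$ has the form $P*F$ described in (V2).

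There are a finite-index subgroup $\Gamma_i\supset H_i$, a homomorphism $\kappa:\Gamma_i\to\Z$ that vanishes on $P$, and a locally bounded function $k:X\to\R$ with $k(\gamma x)=k(x)+\kappa(\gamma)$, with the properties below. For $\gamma\in\Gamma_i$, call $B=\gamma B_0$ and its prongs {\em null}, of {\em level} $k(B)=\kappa(\gamma)$.
\begin{itemize}
\item[(K1)] Along a flow line, $k$ never decreases by more than a fixed constant.
\item[(K2)] Along the forward orbit of $x$ one has $k\to\infty$, unless $x$ is on a null stable prong.
\item[(K3)] A link between null horospheres raises the level by $\lambda_aL+O(1)$ if it is in $\E_0\cup\E_i$, and by at least $2L$ otherwise.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Step 1: ping-pong.} Put $B_0$ at height one in upper half-space. Its neighbors in the graph have Euclidean diameter exponentially small in $L$. Their centers converge to $P$-orbits of translates of the fixed points of the $h_a$. These orbits are distinct. They miss the limit sets of the walls because $\alpha_0(h_a)\ne0$. So some $\delta>0$, independent of $L$, separates all these centers and the limit sets of the cluster from one another.

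Let $L'$ be much larger than $L$. By separability there is a finite-index subgroup $S'\subset S$, containing $S\cap P$, such that the horospheres of $S'B_0$ are $L'$ apart. Consider the orbits of $B_0$ and $W$ under $\Delta=\langle H_i,S'\rangle$. Two of these horospheres are adjacent if they are joined by an edge or their clusters share a wall. In the second case the center of each is in the limit set of that wall.

Suppose $B'$ is adjacent to $B_0$. Consider the chains of adjacencies that start with $B_0,B'$ and never use the same edge or wall twice in succession. The new horospheres and walls reached by such a chain lie within Euclidean distance $C\operatorname{diam}(B')/\delta$ of the center of $B'$. This follows by induction on the length of the chain, by inverting in that center.

Hence the configuration is a tree, and its horoballs and edges form a quasiconvex set. This gives the first two assertions. Moreover, with constants independent of $L$ and $L'$:
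\begin{itemize}
\item[(i)] A geodesic between fixed neighborhoods of two horoballs of the tree passes near each intermediate horosphere, once $L$ is large.
\item[(ii)] Each horoball is at distance at least $L/C$ from the others, and from the walls outside its cluster. Two walls not in a common cluster are at least $L/C$ apart.
\item[(iii)] The common perpendicular of an edge meets a bounded number of walls.
\end{itemize}
The part of the configuration in $X$ is $\Delta$-cocompact. So by (V1) there is a finite-index subgroup $\Gamma_i\supset\Delta$ for which distinct translates of this part are $L'$ apart. Let $\alpha(x)$ be the signed number of walls of $\Gamma_iW$ between a basepoint and $x$. Set $k=t-w\alpha$. The corresponding homomorphism $\kappa$ vanishes on $P$.

{\bf Step 2: the flow.} Choose $R_0$ greater than the diameter of a flow segment of duration $2|w|$. Let $\mathcal N(B)$ be the $R_1$-neighborhood of the horoball of $B$. Choose $R_1$, independently of $L$, so that the walls of a cluster are $R_0$ apart outside $\mathcal N(B)$, and so that it exceeds the constant given by (i) and (V3).

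By (ii), $k$ is within a constant of $k(B)$ on $\mathcal N(B)\cap X$. A flow segment that avoids all the null $\mathcal N(B)$ meets different walls at times at least $2|w|$ apart. Along it, $k$ therefore increases by at least half the duration, minus $|w|$.

Cut a flow segment at its first entry into a null $\mathcal N(B)$, then at its last exit from that neighborhood, then at its next entry into a null neighborhood, and so on. Each passage from one neighborhood to the next lasts at least $L/C$. So it raises the level by at least a third of its duration. This proves (K1). It also shows that $k\to\infty$ unless the orbit returns to one $\mathcal N(B)$ at arbitrarily late times, which proves (K2).

By (iii), an edge raises the level by $n_a\kappa_0(h_a)+O(1)$. A passage between horospheres that are $L'$ apart raises the level by more than $2L$. Any other passage joins two horospheres of one tree. By (i) and (V3) there is no intermediate horosphere. So they are joined by a single edge, which is traversed forwards because the level goes up.

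The flow line of a link thus raises the level by at least $2L$, unless it consists of one passage of this last kind. In that case the link is that edge, by uniqueness. This proves (K3).
\end{proof}

Each $\gamma\in\Gamma/\Gamma_i$ gives a translated level function, with null set $\gamma\Gamma_iB_0$. We call these finitely many functions \emph{basic}, of type $i$. The null sets of one type partition the horospheres, and each is a union of trees.

A sum of $q$ distinct basic functions again satisfies (K1) and (K2), with null set the intersection of the $q$ null sets. For a null unstable prong $u$, let $L_u>0$ be the least rise of a link from $u$ to a null horosphere. The links that attain it are \emph{leading}.

If $q=1$, the leading links are those of $\E_i$. If $q\ge2$ and the null set is not empty, then the types are distinct. A link of $\E_0$ then rises by $1.3qL+O(1)$, and any other link by at least $(2q-1)L$. So in this case the leading links are those of $\E_0$.

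\section{Twisted cohomology}\label{jumps}

Let $k$ be a sum of distinct basic functions. Let $\Gamma'$ be a finite-index subgroup on which their homomorphisms are defined, and let $\kappa$ be the sum of these. Let $E$ be a finite-dimensional complex representation of $\Gamma'$, and let $\gamma$ act on the Laurent series $E((z))$ by $z^{\kappa(\gamma)}\gamma$. To leading order, a cohomology class is a weighted sum of null stable prongs.

\begin{lemma}\label{jump}
Let $\psi$ be a cocycle with values in $E((z))$ that is not a coboundary. There are an integer $\mu$ and an equivariant family of vectors $v_\ell\in E$, indexed by the null stable prongs and not all zero, such that the following hold at each null $B$.

(a) For each unstable prong $u$ at $B$, modulo $(c-1)E((z))$ and higher powers of $z$,
$$\psi(c)\equiv z^{k(B)+L_u+\mu}\sum\pm v_\ell.$$
The sum is over the leading links $(u,\ell)$ modulo $c$, with their intersection signs.

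(b) Suppose $\pi:E\to E'$ is equivariant for the stabilizer of $B$, and $\pi\psi$ is a coboundary on that stabilizer. Then $\sum\pi v_\ell\in(m-1)E'^{\,c}$, where the sum is over the stable prongs at $B$ modulo $m$.
\end{lemma}
\begin{proof}
The cocycle defines an affine action on $E((z))$. Let $f_0:X\to E((z))$ be the equivariant function that vanishes on a bounded fundamental domain. If $x$ and $y$ are a bounded distance apart, then $f_0(x)-f_0(y)$ has valuation at least $k(x)-C$. By (K2),
$$f(x)=\lim_{t\to\infty}f_0(x,t)$$
exists for $x\in\OO$ off the null stable prongs. It is equivariant, and constant along stable leaves. By (K1), $f(x)-f_0(x,t)$ has valuation at least $k(x,t)-C$. So off the null stable prongs, $f$ is locally constant modulo any power of $z$.

At a point of a null stable prong $\ell$ at $B$, let $k(B)+\mu_\ell$ be the supremum of those $j$ for which $f$ is constant nearby modulo $z^j$. The same estimate gives $\mu_\ell\ge-C$. This number does not depend on the point of $\ell$, and is $\Gamma'$-invariant. If every $\mu_\ell$ is infinite, then $f$ is constant, and $\psi$ is a coboundary. So $\mu=\min\mu_\ell$ is finite.

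A stable leaf close to $\ell$ crosses one of the two adjacent unstable prongs at $B$. If it is null, it therefore has higher level. So modulo $z^{k(B)+\mu+1}$ the function $f$ is constant on each side of $\ell$. Let $z^{k(B)+\mu}v_\ell$ be its jump. These jumps are equivariant and not all zero.

For (a), take $x\in u$ in the domain of $f$. Then $f(cx)-f(x)=(c-1)f(x)+\psi(c)$. Modulo $z^{k(B)+L_u+\mu+1}$, the function $f$ changes along the segment from $x$ to $cx$ only at the leading links.

For (b), translate so that the stabilizer of $B$ acts linearly on $E'((z))$. Let $f_x$ be the coefficient of $z^{k(B)+\mu}$ in $\pi f(x)$. The previous paragraph gives $cf_x=f_x$. Join $x$ to $mx$ by a path that runs along $u$, close around the puncture, and out along $mu$. The only null stable prongs of level at most $k(B)$ that it crosses are those at $B$. So $(m-1)f_x=\pm\sum\pi v_\ell$.
\end{proof}

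\begin{proof}[Proof of (\ref{linear})]
{\bf Step 1: weights.} Take a finite-index normal subgroup of $\Gamma$ contained in the group of the given cover and in all the $\Gamma_i$. Choose $n$ so that it contains $n$ times each cusp subgroup, and so that (V2) applies to each $H_i$. Shrink it to be the preimage of a torsion-free normal subgroup of the filled group.

Let $\mathcal Q_i$ be the quotient of the tree of $H_i$ by the intersection of $H_i$ with this subgroup. It is a finite graph. By (V2), $\pi_1\mathcal Q_i$ is a quasiconvex subgroup of the filled group, and so is a retract of a finite-index subgroup. Taking a normal core gives a finite regular cover $M$ of $M_0$. Its cusp subgroups are still $n$ times those of $M_0$.

Let $\mathbb T$ be the identity component of the group of characters $\pi_1M\to\C^*$ that are trivial on all the cusps. For $\chi\in\mathbb T$ and $0\le i\le r$, the sums in (\ref{jump})(a) over the links of $\E_i$ define a square operator
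$$D_i(\chi):\bigoplus_\ell\g^{c'}\otimes\C\longrightarrow\bigoplus_u\g_c\otimes\C.$$
Here $\ell$ and $u$ run over all the prongs of $M$, and the families are twisted by $\chi$. The operator splits over the orbits of trees. After rescaling at each horosphere, the twist amounts to non-zero weights $x_e$ on the links. Because of the retraction, on any one tree every system of weights pulled back from the corresponding graph $\mathcal Q_i$ occurs.

In $\mathcal Q_i$, each prong belongs to $n$ links of $\E_i$. By K\"onig's theorem these links are a union of perfect matchings between the stable and the unstable prongs. The same holds for $\E_0$. A perfect matching lifts to a perfect matching in $M$, because the cusp subgroups are unchanged. For weights supported on a perfect matching, the operator is a direct sum of isomorphisms. Hence every $D_i(\chi)$ is invertible for generic $\chi$.

{\bf Step 2: generic characters.} Call a character $\upsilon$ \emph{good} if $H^1(M;\g\otimes\upsilon)\to H^1(\bdy_f;\g\otimes\upsilon)$ is injective. Each basic function gives an algebraic torus $\{z^\kappa\chi:z\in\C^*,\ \chi\in\mathbb T\}$, which we also call basic.

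Let $\kappa$ come from a sum of distinct basic functions, and let $\chi$ be generic. If $\psi$ is a coboundary on the free cusps, then the left side of (\ref{jump})(a) vanishes. By Step 1 all the $v_\ell$ vanish, so $\psi$ is a coboundary. Thus $z^\kappa\chi$ is generically good.

By (K2), $\kappa$ vanishes only on the null cusps. Among characters that are trivial on the same cusps, goodness is an open condition. So a generic point of any product of basic tori is good, and is non-trivial on each controlled torus.

Now consider one basic torus, with $d$ null cusps in $M$. At a generic point the boundary cohomology $H^1$ with coefficients in $\vv$ has dimension $2d$. The torus is closed under inversion, so by duality the image of $H^1(M;\vv\otimes\upsilon)$ has dimension $d$. At each null cusp the class of $a(c)$ lies in the line $(\vv_c)^m$, which is the annihilator of $I_B$. The argument above shows that these classes determine $a$. Hence they may be prescribed arbitrarily.

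{\bf Step 3: cup products.} Let $b\in H^1(M;\g)$ be non-zero and represented by a form that vanishes near $\bdy_f$. We claim that for generic $\upsilon$ in some basic torus there is $a\in H^1(M;\vv\otimes\upsilon)$ with
$$[b,a]\ne0\in H^2(M,\bdy_f;\g\otimes\upsilon).$$
Suppose not. A primitive of $b$ on $X$ is a constant $F_B$ near each horosphere $B$. Let $E=\g\otimes\chi\otimes\C[\epsilon]/(\epsilon^2)$, with the flat connection deformed by $\epsilon b$. Near each $B$ it splits into two copies of $\g\otimes\C$. With a suitable sign convention, parallel transport from $B'$ to $B$ is $1+\epsilon\operatorname{ad}(F_{B'}-F_B)$.

Fix a basic torus, and let $L_*$ be the rise of its test links. This is the largest of the $L_u$. Working over $\C((z))$, choose $a$ with $a(c)\equiv z^{k(B)+L_*}w_B$, where $0\ne w_B\in(\vv_c)^m$. By assumption $a$ lifts to a cocycle $\psi$ in $E((z))$ whose $\epsilon$-part is a coboundary on each free cusp.

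Apply (\ref{jump}), and write the jumps as $v_\ell+\epsilon\eta_\ell$ in the splitting at the horosphere of $\ell$. Since $w_B\ne0$ we have $\mu\le0$, and invertibility of $D_i(\chi)$ rules out $\mu<0$. So $\mu=0$, and
$$\sum\pm x_ev_\ell=w_u,\qquad \sum\pm x_e\left(\eta_\ell+[F_{B'}-F_B,v_\ell]\right)=0,\qquad \sum_{\ell\text{ at }B'}\eta_\ell\in I_{B'}.$$
The first two equations hold in $\g_c$ for each $u$. Here $w_u=w_B$ if $u$ carries test links, and $w_u=0$ otherwise.

The first two equations determine $v$ and $\eta$ as rational functions of the weights. So the third holds whenever they are non-singular, in particular for all weights supported on a perfect matching. Then $v_\ell$ and $\eta_\ell$ are proportional to $1/x_e$, where $e$ is the link matched to $\ell$. Different prongs at one cusp have independent weights. Hence each $\eta_\ell\in I_{B'}$.

Any given test link $(u,\ell)$ of a null tree belongs to such a matching. Its vector $v_\ell\in\vv^{c'}$ is non-zero and orthogonal to $I_B$, so it is a multiple of $n'\otimes n'-\frac14\operatorname{Id}$. The elements $p\wedge n'$ and $n\otimes n-\frac14\operatorname{Id}$ of $\g^c$ are orthogonal to $I_{B'}$. Pair the second equation with them. This shows that $F_{B'}-F_B$ is orthogonal to
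$$[n'\otimes n',\,p\wedge n']=\pm\,p\odot n'\qquad\text{and}\qquad[n'\otimes n',\,n\otimes n]=\pm\cos\vartheta\sin\vartheta\ e\wedge n.$$
So it is invisible to $(u,\ell)$. Every translate of a test link lies in a null tree of some basic function. By (\ref{test}) $b=0$, which proves the claim.

{\bf Step 4: the cover.} Let $K_M=\ker(H^1(M;\g)\to H^1(\bdy_f;\g))$. By Step 3 and induction on dimension there is a list of basic tori, including each at least once, such that generic $\upsilon_1,\dots,\upsilon_q$ in them satisfy:
\begin{itemize}
\item for generic $a_j\in H^1(M;\vv\otimes\upsilon_j)$, the map $b\mapsto([b,a_j])_j$ is injective on $K_M$, and $a_j$ is non-zero on its null cusps;
\item every non-empty product of $\upsilon_j$ with distinct indices is good, and is non-trivial on each controlled torus.
\end{itemize}
Tuples of characters with distinct large prime orders are Zariski dense, so choose the $\upsilon_j$ of this kind. Let $N\to M$ be the corresponding cyclic cover, with group $A$.

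The hyperbolic holonomy is defined over a number field. Over that field, every non-trivial character of $A$ is Galois conjugate to one of the products above. So it is good, and $K=K_M$. This proves (a).

Let $a=\sum(a_j+\bar a_j)$. The controlled tori have no cohomology twisted by $\upsilon_j$, so $a$ is a class relative to $\bdy_c$. For generic $a_j$ it satisfies (b). If $0\ne b\in K$, then $[b,a]\ne0$ in $H^2(N,\bdy_f;\g)$, and (c) follows by duality.
\end{proof}

\section{Stretching the cusps}\label{stretch}

\begin{proposition}\label{str}
Let $\rho$ be convex and flexible on $N$, round on $\bdy_f$ and standard on $\bdy_c$. Let $\omega\in H^1(N;\Z)$ be primitive, zero on each free torus and non-zero on each controlled torus $T_j$. Represent the shape of $T_j$ by a quadratic form $g_j$, and let $t_j>0$.

Then some cyclic cover dual to $\omega$ has a convex flexible representation that is standard, of shape $g_j+t_j\omega^2$, on every torus over $T_j$. Its holonomies on the free tori are round, and are as close as desired to those of $\rho$.
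\end{proposition}

On a cyclic cover the flatness equations form a recurrence, in which the labels on the controlled tori are a forcing term. We need a periodic response to slow forcing. The difficulty is that the linear part may have multiple roots on the unit circle.

Let $f(y,u)=0$ be a real-analytic recurrence of finite range for sequences $y_n$ and $u_n$, with as many equations as components of $y$, and with $f(0,0)=0$. Its derivative in $y$ at $0$ is $\mathsf P(\mathsf S)$, where $\mathsf S$ is the shift and $\mathsf P$ is a matrix of Laurent polynomials. Assume $\det\mathsf P(1)\ne0$.

Let $d$ be the number of roots of $\det\mathsf P$ on the unit circle, with multiplicity. By adding a dummy equation we may assume $d\ge1$. Fix $1-1/d<\gamma'<\gamma<1$. For a large integer $\Lambda$ set
$$\eps=\Lambda^{-1/3},\quad \mathsf J=\lceil\eps^{-\gamma'}\rceil,\quad\mathsf K=\lceil\eps^{-\gamma}\rceil,\quad\|u\|_*=\int_{-\pi}^\pi|\hat u(\theta)|\exp\left(|\theta/\eps|^\gamma\right)\frac{d\theta}{2\pi}.$$
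This is a Banach algebra norm, and it dominates the supremum norm. Below, $C$ and $c_0$ denote positive constants independent of $\Lambda$.

\begin{lemma}\label{pulse}
Let $u^\sigma$ be sequences that depend holomorphically on $\sigma$ for $|\sigma|\le\Lambda^{1/2}$, and are real for real $\sigma$. Suppose $\|u^\sigma\|_*=O(\eps)$, and that they are supported in a bounded number of fixed intervals of length $O(1/\eps)$ in $[\Lambda/10,9\Lambda/10]$.

For large $\Lambda$ there are integers $0\le\sigma\le C\mathsf J$ and $0\le p<2^d$ with the following property. Form a periodic sequence from $p$ copies of $u^0|[0,\Lambda)$ followed by $u^\sigma|[0,\Lambda+\sigma)$. For each $u$ of the same period within $e^{-c_0\mathsf K}$ of it, there is a periodic solution $y=O(\eps)$ of $f(y,u)=0$ at which $\partial_yf$ is invertible.
\end{lemma}
\begin{proof}
{\bf Step 1: an approximate solution.} Multiply $\mathsf P(e^{i\theta})^{-1}$ by a Gevrey cut-off that equals $1$ near $\theta=0$, and truncate the Fourier series at degree $1/\eps$. This gives a uniformly bounded multiplier $\mathsf R$, with $1-\mathsf P\mathsf R=O(e^{-c_0\mathsf K})$ near $\theta=0$.

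Write $f=\mathsf Py+g$. On a ball of radius $O(\eps)$ for $\|\cdot\|_*$, the map $y\mapsto-\mathsf Rg(y,u^\sigma)$ contracts by a factor $O(\eps)$. Let $y^\sigma$ be the $\mathsf K$-th iterate of $0$. Up to a negligible error $f(y^\sigma,u^\sigma)=(1-\mathsf P\mathsf R)g$. Because of the weight in the norm, this is $O(e^{-c_0\mathsf K})$ in the supremum norm.

Each iteration widens the support by $O(1/\eps)$. So $y^\sigma$ is supported in $[\Lambda/20,19\Lambda/20]$, and is $O(\Lambda^{-d-1})$ outside a bounded number of intervals of length $O(1/\eps)$. It is holomorphic in $\sigma$. These approximate solutions can be concatenated.

{\bf Step 2: the linearization.} Rewrite $\partial_yf$ as a first-order system. At $0$ it splits into a central part $y_{n+1}-Ay_n$ and a hyperbolic part that is invertible on $\ell^\infty$. Here $A$ is a $d\times d$ matrix whose eigenvalues have modulus one and are not $1$.

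The splitting persists after changes of basis of size $1+O(\eps)$ in the source and the target. Indeed the linearized equations for removing the off-diagonal blocks have constant coefficients, and their symbols are invertible on the unit circle because the two spectra have different moduli. By the implicit function theorem, the changes of basis are holomorphic in the data, and depend exponentially weakly on distant terms.

So along $(y^\sigma,u^\sigma)$ we obtain central matrices $A_n=A+O(\eps)$. Outside a bounded number of intervals of length $O(1/\eps)$, the error is $O(\Lambda^{-d})$. For each $\delta>0$ there is a norm of distortion $O(\delta^{1-d})$ in which $\|A^{\pm1}\|\le1+\delta$. Use $\delta=\eps^{1/d}$ on those intervals and $\delta=1/\Lambda$ between them. It follows that all partial products of
$$B(\sigma)=A_{\Lambda-1}\cdots A_0,$$
and their inverses, are $O(e^{\mathsf J})$.

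The central monodromy of the periodic sequence in the statement is $A^\sigma B(\sigma)B(0)^p+O(e^{-c_0\Lambda})$. So it suffices to find $\sigma$ and $p$ with
\begin{equation}\label{det}|\det(1-A^\sigma B(\sigma)B(0)^p)|\ge e^{-C\mathsf J}.\end{equation}
For then the periodic linearization has an inverse of norm $e^{O(\mathsf J)}$. Since $\mathsf J=o(\mathsf K)$, Newton's method finishes the proof.

{\bf Step 3: the choice of $\sigma$ and $p$.} We first obtain (\ref{det}) for $p=-1$. Let $A=A_sA_u$ be the Jordan decomposition, and expand
$$\det\left(1-A_s^jA_u^\sigma B(\sigma)B(0)^{-1}\right)=\sum_\lambda\lambda^jh_\lambda(\sigma).$$
The $\lambda$ form a fixed finite subset of the unit circle. The $h_\lambda$ are holomorphic, and are $e^{O(\mathsf J)}$ on $|\sigma|\le\Lambda^{1/2}$. Also $\sum\lambda h_\lambda(0)=\det(1-A_s)\ne0$.

Hermite interpolation gives a polynomial $\sum Q_nz^n$ that is congruent to $\lambda$ modulo $(z-\lambda)^{\mathsf J}$ for each $\lambda$. Its degree is at most $C\mathsf J$, and $\sum|Q_n|\le C^{\mathsf J}$. For polynomials $h$ of degree less than $\mathsf J$ it satisfies $\sum_nQ_n\lambda^nh(n)=\lambda h(0)$. Apply this to the Taylor polynomials of the $h_\lambda$:
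$$\sum_nQ_n\sum_\lambda\lambda^nh_\lambda(n)=\det(1-A_s)+O\left((C\mathsf J\Lambda^{-1/2})^{\mathsf J}\right).$$
The error tends to zero. So (\ref{det}) holds for $p=-1$ and some integer $0\le\sigma\le C\mathsf J$.

As a function of $p$, the determinant in (\ref{det}) is a linear function of the $p$-th power of $B(0)$ acting on the exterior algebra. By Cayley--Hamilton, its value at $-1$ is a combination of its values at $0,\dots,2^d-1$, with coefficients $e^{O(\mathsf J)}$. This gives (\ref{det}).
\end{proof}

\begin{proof}[Proof of (\ref{str})]
Give a controlled torus a single vertex and edges $m,c$, with $\omega(c)=0$ and $\omega(m)=q>0$. In a suitable basis $e_0,\dots,e_3$ the labels are
$$c=\exp Z,\qquad m=\exp(X_++X_-+\tau''Z),$$
where $Z=E_{20}+E_{32}$, $X_+=\tau'E_{10}$ and $X_-=\tau'E_{31}$. The matrices $X_\pm$ and $H=E_{11}-\frac14\operatorname{Id}$ commute with $Z$.

Given a periodic sequence $\phi_n$, keep the label $c$ on every sheet of the cyclic cover, and label the lift of $m$ that starts on sheet $n$ by
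$$m\exp(u_nH),\qquad u_n=\phi_{n+q}-\phi_n.$$
This is flat. A torus of the cover corresponds to a residue class of sheets, say with $l$ elements. The product of its $m$-labels is conjugate, by a power of $\exp H$, to
$$\prod\exp(e^{\phi_n}X_++e^{-\phi_n}X_-+\tau''Z)=\exp(a_+X_++a_-X_-+a_0E_{30}+l\tau''Z),$$
where $a_\pm=\sum e^{\pm\phi_n}$. Conjugating by the flows of $X_+$ and $H$ removes $a_0$ and replaces both $a_\pm$ by $\sqrt{a_+a_-}$. So this torus is standard, and its shape has been stretched orthogonally to $c$ by the factor $\sqrt{a_+a_-}/l$. We need this factor to be a given number $s>1$, which depends on the torus.

The equation $\Phi=0$ on the cover is a recurrence with input $u$. On constant sequences its derivative is onto, by flexibility and (\ref{Phi}). Freezing some of the unknowns gives a square system with $\det\mathsf P(1)\ne0$.

Let $\Psi$ be a Gevrey function, of class less than $1/\gamma$, that increases from $0$ to $1$ on $[0,1]$. Using translates of $\Psi(\eps n)$ for the four transitions, let $\phi_n$ be a smoothing of the function that equals $b_+$ on $[\Lambda/8,3\Lambda/8]$, equals $-b_-$ on $[5\Lambda/8,7\Lambda/8]$, and vanishes elsewhere. Then $\|u\|_*=O(\eps)$. Determine $b_\pm(\sigma)$ by the two equations
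$$\sigma+\sum_{n=0}^{\Lambda-1}e^{\pm\phi_n}=s(\Lambda+\sigma).$$
After division by $\Lambda$ these converge to $\frac12+\frac14(e^{\pm b_+}+e^{\mp b_-})=s$. This system has the non-degenerate solution $b_\pm=\cosh^{-1}(2s-1)$. So $b_\pm(\sigma)$ are holomorphic for $|\sigma|\le\Lambda^{1/2}$, and (\ref{pulse}) applies.

Whatever $\sigma$ and $p$ it selects, $e^{\pm\phi}$ has average $s$ over a period. By Gevrey regularity, its average over each residue class modulo a divisor of $q$ is $s+O(e^{-c_0\mathsf K})$. Multiply $\phi$ on the sheets of each torus by a factor $1+O(e^{-c_0\mathsf K})$, so that the stretch is exactly $s$. The lemma permits this change.

The resulting solution is a flat connection by (\ref{Phi})(a), and is $O(\eps)$-close to the lift of $\rho$. It is flexible because the linearization is onto. The parallel covector on a controlled torus is $e^{\pm\phi_n/4}\xi$, and $\phi$ is bounded independently of $\Lambda$. So the solution is convex by (\ref{stable}).
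\end{proof}

\section{Gluing the pieces}\label{proofs}

\begin{proof}[Proof of (\ref{shapes})]
Take $M_0$ and $T$ from (\ref{linear}). On a controlled torus of $M_0$ over $T_j$, including the case $j=0$, let $g$ represent the hyperbolic shape. Represent $\tau_j$ by a form $g'$ with $g'-g$ positive definite. Write
$$g'=g+t_1\omega_1^2+t_2\omega_2^2+t_3\omega_3^2,$$
where $t_i>0$ and the $\omega_i$ are pairwise independent rational covectors. The squares form a basis, so such an expression persists when $g$ is perturbed.

For each $i$, apply (V2), killing $nP$ at $T$, and $n$ times the slope $\ker\omega_i$ at each controlled torus. The image of each controlled cusp group is virtually $\Z$. So it is detected by a homomorphism to $\Z$ from a finite-index subgroup of the filled group. Pass to a normal core and take a generic combination of the conjugates. This gives a finite cover of $M_0$ with an integer class that vanishes on the free tori, and is a non-zero multiple of $\omega_i$ on each controlled torus. Take a common cover for $i=1,2,3$.

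Apply (\ref{linear}) and (\ref{base}) above this cover, with the free holonomies in $U_0$. Then apply (\ref{str}) three times, using the pullbacks of the three classes, made primitive. We obtain a convex flexible representation on a finite cover $N$. Its free holonomies are round and lie in $U_0$, and its controlled tori are standard with exactly the shapes $\tau_j$.

By (\ref{Phi}), the controlled tori can now be given any holonomies sufficiently near these. On those over $T_0$ choose a round holonomy in $U_0$. The resulting representation is convex by (\ref{stable}), and (\ref{glue}) completes the proof.
\end{proof}

\begin{proof}[Proof of (\ref{main})]
Choose a spanning tree of the dual graph of $Y$, rooted at a piece that meets $\bdy Y$. For the root, let $T_0$ be a component of $\bdy Y$. For any other piece, let $T_0$ be the torus that leads to its parent. Give each $T_0$ the hyperbolic shape of the piece for which it was chosen, and give every other torus any shape.

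Apply (\ref{shapes}) to the pieces, starting at the root. For each child, take $U_0$ to be the neighborhood that its parent has supplied for their common torus. This gives a cover $N_v$ of each piece $Y_v$. On each torus that is not some $T_0$, fix a round holonomy in the neighborhoods supplied by the one or two adjacent sides.

Now work from the leaves. We choose a finitely supported, rational probability distribution of convex representations on each $N_v$. Such a distribution induces a distribution of holonomies on each torus of $Y_v$, by weighting the tori above it by their degrees. Suppose the children of $v$ have been treated. Choose the $\theta_j$ on the tori leading to them independently, with the distributions that the children induce, and use the fixed holonomies elsewhere. Each choice is realized by (\ref{shapes}). In the end, the two sides of every interior torus induce the same distribution.

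By (V2) and residual finiteness, for a suitable $n$ each $N_v$ has a finite cover $\widetilde N_v$ in which every torus is the cover corresponding to $nH_1$ of the torus of $Y$ below it; compare \cite{PW}. Let $d_v$ be its degree over $Y_v$, and let $D$ be sufficiently divisible. For a representation of probability $\varpi$, take $D\varpi/d_v$ copies of $\widetilde N_v$.

Over one side of an interior torus, the number of boundary tori with a given holonomy is $D/n^2$ times the probability of that holonomy. So the tori over the two sides can be paired, respecting holonomy. Glue them by lifts of the gluing maps. A component of the result is a finite cover of $Y$ to which (\ref{glue}) applies.
\end{proof}

\begin{proof}[Proof of (\ref{char})]
One direction is (\ref{main}). A closed decomposable properly convex $3$-manifold is virtually the product of a surface and a circle, which is excluded because $Y$ is not Seifert fibered. So Benoist's theorem \cite{Be} splits the double along tori and Klein bottles into hyperbolic manifolds. Every incompressible torus is then peripheral in this splitting, and a further finite cover removes the Klein bottles.
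\end{proof}

\section{Appendix: routine proofs}

\begin{proof}[Proof of (\ref{coords})]
Take logarithms. A commuting pair near the standard one has a cyclic vector, so it is multiplication on a quotient of $\R[x,y]$ with basis $1,x,y,|\zeta|^2$. The ideal is generated by a unique relation
$$\zeta^2=\alpha|\zeta|^2+\alpha'\zeta+\beta\bar\zeta+\nu$$
with small complex coefficients. All small coefficients occur, since this is a complete intersection. The ideal does not depend on the cyclic vector, and determines the pair up to conjugacy.

By the implicit function theorem, a unique small affine substitution in $x$, together with a translation of $y$, removes $\alpha$ and $\alpha'$. Its linear part records $\tau$, and its translation part is fixed by the trace condition. The argument applies to families, including first-order ones, and this proves the first assertion.

The involution that is $+1$ on $\s$ and $-1$ on $\vv$ replaces a representation by its dual. This substitutes $-\zeta$ for $\zeta$, so it sends $(\tau,\beta,\nu)$ to $(\tau,-\beta,\nu)$.
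\end{proof}

\begin{proof}[Proof of (\ref{semi})]
Lift the transition graph of the Markov partition to $X$. Its vertices are the $\Gamma$-translates of the rectangles, and two whose interiors meet in $\OO$ are joined by a directed path. These interiors cover $\OO$ minus a countable set, so the lifted graph is connected. Hence the fundamental group of the transition graph surjects onto $\Gamma$. The graph is strongly connected, so this group is generated by the directed loops at $R$. The Zariski closure of a semigroup is a group, which gives density.

Fix $h_0\in\Sigma$ with $\alpha_0(h_0)\ne0$. For each $h\in\Sigma$, the class $\alpha_0$ is non-zero on $h$ or on $h_0h$. The number of directed loops grows exponentially, so we obtain infinitely many regular closed orbits. These are loxodromic, and different orbits have no conjugate non-trivial powers.
\end{proof}

\begin{proof}[Proof of (\ref{test})]
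We first show that a linear map $\phi:\s\to\vv$ with $\phi(J)\in[\vv,J]$ for all nilpotent $J$ has the form $[F,\cdot\,]$. Such maps form a submodule of $\Hom(\s,\vv)$. The complexification of $\vv$ is the space of polynomials in $z,\bar z$ of bidegree at most $(2,2)$. That of $\Hom(\s,\vv)$ has summands of bidegrees $(4,2)$, $(0,2)$ and $(2,2)$, and their conjugates.

The first three summands contain maps whose values on $J=\partial_z+\partial_{\bar z}$ are $z^2\bar z^2$, $\bar z^2$ and $z\bar z^2$, respectively. None of these is in the image of $J$. So the submodule is a single copy of $\vv$, as claimed.

For a stable prong $\ell$, let $J_\ell=*\log c'=\pm p'\wedge n'$, where $*$ is the Hodge star on $\s$. By (\ref{semi}) there is a finite set $\mathcal L_0$ of stable prongs crossing $R$ such that:
\begin{itemize}
\item the $J_\ell$ span $\s$;
\item the conditions $\phi(J_\ell)\in[\vv,J_\ell]$ already imply that $\phi=[F,\cdot\,]$;
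\item the vectors $p'$ lie on no quadric other than the light cone.
\end{itemize}
Let $s_1,\dots,s_j\in\Sigma$ generate $\Gamma$, and put $\mathcal L=\mathcal L_0\cup\bigcup s_i\mathcal L_0$. Choose $\mathcal U$, generic with respect to $\mathcal L$, so that its vectors $p$ also lie on no other quadric. The same is then true of $h^{-1}\mathcal U$.

Consider the links $h^{-1}\mathcal U\times\mathcal L$, and treat the two components of $F$ separately. For the component in $\vv$, invisibility says
$$F_{B'}(p,J_\ell p)=F_B(p,J_\ell p).$$
The right side is linear in $J_\ell$, and the vectors $p$ detect traceless quadratic forms. So each linear relation among the $J_\ell$ holds among the $[F_{B'},J_\ell]$. Hence there is a unique $F_1\in\vv$ with $[F_{B'}-F_1,J_\ell]=0$ for all $\ell\in\mathcal L$.

For the component in $\s$, invisibility says $\langle p,(*F_{B'})p'\rangle=\langle p,(*F_B)p'\rangle$. In the same way $(*F_{B'})p'=\phi p'$ for a linear map $\phi$. Since $\langle\phi p',p'\rangle=0$, the map $\phi$ is skew plus a scalar. Hence there is a unique $F_1\in\s$ such that $*(F_{B'}-F_1)$ preserves the line of $p'$ for all $\ell\in\mathcal L$.

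In both cases $F_1$ is already determined by $\mathcal L_0$. Translating the links by $\gamma\in\Gamma$ defines $F_\gamma$. Since $s_i\mathcal L_0\subset\mathcal L$, we have $F_{\gamma s_i}=F_\gamma$. So $F_\gamma$ does not depend on $\gamma$. Equivariance now gives $F_1=\gamma F_1+b(\gamma)$, and $b$ is a coboundary.
\end{proof}

\end{document}
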